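# Semi-Streaming Bipartite Matching and Vertex-Capacitated Flows in $\widetilde O(n^{1/3})$ Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many passes over the edges does an algorithm with $\widetilde O(n)$ memory need to find a maximum matching in an $n$-vertex bipartite graph? The best known bound is $n^{2/3+o(1)}$. It follows from the recent $n^{1/3+o(1)}$-pass reachability algorithm of Hoppenworth, Li, Mahabadi, and Tarnawski [HLMT26], through a reduction that cannot go below $\sqrt n$ passes.

We give a deterministic semi-streaming algorithm that finds an exact maximum bipartite matching, and more generally an exact maximum flow in a directed graph with vertex capacities, in $\widetilde O(n^{1/3})$ passes. For every $k\le n^{1/3}$, it can be run in $\widetilde O(k)$ passes and $\widetilde O(n^2/k^3)$ space. The algorithm divides the vertices into *windows* and repeatedly solves a convex problem in each window. An energy argument shows that the solutions change little in total, and a new sketch lets us pay only for the change.

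## 1 Introduction

A graph streaming algorithm reads the edges of an $n$-vertex graph in an order that it does not control, possibly many times. It is *semi-streaming* if it uses $\widetilde O(n)$ words of memory [FKM+05]. The main measure of its cost is the number of passes.

Exact **maximum bipartite matching** is a central problem in this model. It contains directed reachability as a special case, and the best algorithms for it are built on reachability. They have two phases:

- Find a matching that is within $q$ edges of optimal. This takes $\widetilde O(n/q)$ passes [AJJST22].
- Find the $q$ missing augmenting paths one at a time, each by a reachability computation.

If reachability takes $P$ passes, the best choice of $q$ gives $\widetilde O(\sqrt{nP})$ passes. Hoppenworth, Li, Mahabadi, and Tarnawski [HLMT26] reduced $P$ from $n^{1/2+o(1)}$ to $n^{1/3+o(1)}$, which improved the bound for matching from $n^{3/4+o(1)}$ to $n^{2/3+o(1)}$. No progress on reachability can take this approach below $\sqrt n$ passes. Interior point methods stop at the same place, since they use about $\sqrt n$ iterations.

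We show that the exponent $1/3$ can be reached for matching itself.

### 1.1 Our results

We state our result for flows, which include matching as a special case.

**Theorem 1 (Streaming maximum flow).** *Let $1\le k\le n^{1/3}$. There is a deterministic streaming algorithm that computes an exact maximum $s$–$t$ flow and a minimum vertex cut using $\widetilde O(k)$ passes and $\widetilde O(n^2/k^3)$ space, in simple $n$-vertex directed graphs with polynomially bounded integer vertex capacities.*

The proof is in Section 4. Taking $k=n^{1/3}$ gives the following.

**Corollary 2.** *There are deterministic semi-streaming algorithms that use $\widetilde O(n^{1/3})$ passes and compute*

- *a maximum matching and a minimum vertex cover in a bipartite graph,*
- *a maximum set of vertex-disjoint paths between two vertex sets of a directed graph, and*
- *the set of vertices reachable from a source in a directed graph.*

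The first two items are standard flow problems. For the third, give each vertex capacity $n$ and connect it to the sink through a private vertex of capacity $1$. A maximum flow uses exactly the private vertices of the reachable vertices. This item removes the randomness and the $n^{o(1)}$ factor from the reachability bound of [HLMT26].

Theorem 1 does not handle edge costs, so it does not imply the weighted shortest-path result of [HLMT26]. We bound only passes and space. Our computations in memory use exhaustive search and can take exponential time.

### 1.2 Flows across windows

We work with networks in which the streamed arcs have no capacities.

**Definition 3 (Split network).** A *split network* is a directed graph with two kinds of arcs. *Stored arcs* have finite capacities $c_e$ and are held in memory. *Free arcs* have infinite capacity and arrive in the stream without repetition. Every free arc goes from $V^+$ to $V^-$, for two known disjoint vertex sets $V^+$ and $V^-$.

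Replacing each vertex by a stored arc turns a vertex-capacitated graph into a split network.

Suppose that the vertices other than the terminals $s,t$ are partitioned into *windows*. An arc is *crossing* if it joins two different windows. Given a parameter $h$, let $\operatorname{len}(e)=1/h$ for crossing arcs and $\operatorname{len}(e)=n^{-2}$ for all other arcs. For a potential $x$ and an arc $e=(u,v)$, write $z_e(x)=x_u-x_v$.

**Theorem 4 (Windowed flows).** *Consider a split network whose $\nu\le n^2$ nonterminal vertices form windows of size at most $N\le n$. Suppose that $s$ and $t$ meet only stored arcs, and that the capacity leaving $s$ and the capacity entering $t$ are each at most $F$. Let $F$ and all capacities lie in $[n^{-O(1)},n^{O(1)}]$, let $1\le h\le n$, and let $1/\varepsilon$ be polylogarithmic.*

*Using $\widetilde O(h)$ passes and $\widetilde O(\nu+\nu N/h^2)$ additional space, we can deterministically compute a set $K$ of at most $\nu$ free arcs and a potential $x$ with $x_s=1$ and $x_t=0$ such that:*

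1. *$z_e(x)\le\operatorname{len}(e)$ for every free arc $e$.*
2. *The stored arcs and $K$ support an $s$–$t$ flow of value at least*
$$\sum_{e\text{ stored}}c_e\,\bigl(z_e(x)-\operatorname{len}(e)\bigr)_+-\varepsilon F.$$

To interpret this, note that by Item 1 every feasible flow $f$ satisfies
$$\operatorname{val}(f)=\sum_e f_ez_e(x)\le\sum_{e\text{ stored}}c_e\bigl(z_e(x)-\operatorname{len}(e)\bigr)_++\sum_e f_e\operatorname{len}(e).\tag{1}$$
Thus the theorem competes with every flow whose paths use far fewer than $h$ crossing arcs on average. We apply it with $N\approx n/k$ and $h=\widetilde O(k)$.

### 1.3 Related work

Liu, Song, Zhang, Zhang, and Zhou [LSZ+23] compute exact bipartite matchings in $\widetilde O(\sqrt m)$ passes for graphs with $m$ edges. Van den Brand, Song, and Weng [BSW26] solve minimum-cost flow with edge capacities in $\widetilde O(\sqrt n)$ passes and $\widetilde O(n^{3/2})$ space. With that much space, Theorem 1 solves its more restricted problem in $\widetilde O(n^{1/6})$ passes. Guruswami and Onak [GO16] showed that semi-streaming matching requires $\Omega(\log n/\log\log n)$ passes.

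We build on several known ideas.

- Section 4 adapts to streams the weak directed expander hierarchy with stars of Bernstein, Blikstad, Li, Saranurak, and Tu [BBL+25]. It uses the cut-matching game of [KKOV07].
- Section 5 uses Peaceman–Rachford splitting [LM79]. Our rule for raising masses resembles width reduction [CKM+11], and normalizing a barrier to total weight $\widetilde O(n)$ follows Lee and Sidford [LS14].
- Loading a skeleton whose size is proportional to the progress made is the idea of [HLMT26] for reachability. Section 6 develops an analogue for flows.

### Organization

Sections 2 and 3 give an overview and preliminaries. Section 4 derives Theorem 1 from Theorem 4. Section 5 proves Theorem 4, using a sketch that is constructed in Section 6. Appendix A treats numerical precision and workspace.

## 2 Technical Overview

### 2.1 Choosing the windows

In an acyclic graph with a known topological order, we can cut the order into $k$ windows of size $n/k$. Every path then has fewer than $k$ crossing arcs. In a general graph, an expander hierarchy provides an order and a set of artificial *hubs* with a similar effect: every flow can be rerouted to use $\widetilde O(k)$ crossing arcs per path. Building the hierarchy requires flow computations, and we perform these with Theorem 4, one level at a time.

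### 2.2 Paying for change

We alternate between optimizing the potentials inside all windows and optimizing them along the crossing arcs. Information travels across one window boundary per round, so we expect about $h$ rounds. The difficulty is that solving even one window from scratch may take polynomially many passes.

We replace the constraints of the free arcs in a window by a smooth barrier $B$, scaled by $\mu\approx F/\nu$. Suppose that the solution in a window moves by Bregman divergence $d$ with respect to $B$. Roughly, this means that about $d$ vertices move noticeably relative to their neighbors. We show that the new solution can then be found in polylogarithmically many passes and $\widetilde O(Nd)$ space.

It remains to bound the total divergence. The bound $\widetilde O(\nu)$, which one expects from the size of the barrier, would lead to $\sqrt n$ passes. To improve it, we change the objective slowly, at rate about $1/h$, and we track the energy of the *increments* of the iteration. The slow change supplies only about $F/h$ energy in total, and divergence $d$ consumes energy $\mu d$. The total divergence is therefore $\widetilde O(\nu/h)$, or $\widetilde O(\nu/h^2)$ per round. This explains the space bound $\nu N/h^2$.

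The energy is measured in a norm given by vertex *masses*, and the right masses depend on the unknown flow. We raise a mass whenever its vertex is out of balance. Each increase also consumes energy, so the same argument bounds the total mass.

### 2.3 A skeleton for flows

A window can have $N^2$ arcs, and we may store only $\widetilde O(Nd)$. A spectral argument selects $\widetilde O(Nd)$ arcs to be stored exactly. On the remaining arcs, every move of divergence $d$ is a smooth deformation plus an arbitrary motion of $\widetilde O(d)$ vertices. A spectral sparsifier accounts for the first part, and weighted degrees account for the second.

## 3 Preliminaries

We write $a_+=\max(a,0)$ and $p=\lceil\log_2n\rceil$. The notation $\widetilde O$ hides powers of $\log n$, and we assume that $n$ is large and $\varepsilon\le1/10$. A flow has *congestion* $\gamma$ if $f_e\le\gamma c_e$ on all stored arcs. We write $c(S,T)$ for the capacity of the stored arcs from $S$ to $T$. For a differentiable convex function $B$, let
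$$D_B(x',x)=B(x')-B(x)-\langle\nabla B(x),x'-x\rangle.$$

We use two standard deterministic tools. The first is the sparsifier of [BSS12] combined with merge-and-reduce, and the second is the greedy spanner. See [McG14] for both.

**Fact 5.** *Given an undirected graph on $N$ vertices as a stream, one pass and $\widetilde O(N)$ space suffice to compute:*

1. *for positive edge weights with Laplacian $\mathbf L$, a reweighted subgraph with $\widetilde O(N)$ edges whose Laplacian satisfies $\mathbf L\preceq\widetilde{\mathbf L}\preceq2\mathbf L$;*
2. *if $N\le n$, a subgraph with $O(N)$ edges in which the endpoints of every input edge are at most $2p$ hops apart.*

## 4 Streaming Maximum Flow

This section proves Theorem 1, assuming Theorem 4. Let $G$ be a split network on a set $V$ of $n$ vertices. It has $\widetilde O(n)$ stored arcs with polynomially bounded positive integer capacities.

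### 4.1 Orders and hubs

An arc is *backward* in an ordered partition of $V$ if its head lies in an earlier part than its tail. Let $\mathcal P_0$ be an ordered partition into singletons that lists $V^+$ first. Let $R_1$ be the set of all stored arcs, and let $L=1+\lceil\log_2c(R_1)\rceil$.

We build levels $j=1,\dots,L$. Let $d_j(v)$ be the total capacity of the arcs of $R_j$ with tail $v$. Level $j$ consists of an ordered partition $\mathcal P_j$ and a set $C_j\subseteq V$. The set $R_{j+1}$ contains the stored arcs that are backward in $\mathcal P_j$, together with the arcs of $R_j$ whose tail is not in $C_j$.

Fix $\psi=1/\operatorname{polylog}n$, to be chosen in Lemma 7. For each part $P\in\mathcal P_j$, create a *hub*, and join it to each $v\in P\cap C_j$ by two opposite stored arcs of capacity $\psi d_j(v)$. Let $G_i$ be $G$ together with the hubs of the levels $j<i$. We also *keep* a set of $\widetilde O(n)$ free arcs in memory. Each level will have three properties.

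- **(H1)** No free arc is backward in $\mathcal P_j$.
- **(H2)** $c(R_{j+1})\le c(R_j)/2$.
- **(H3)** Every demand vector that is supported on $C_j$, sums to zero on each part of $\mathcal P_j$, and is bounded in absolute value by $d_j$ can be routed in $G_j$ with congestion $1/(\psi L)$, using only kept free arcs.

The next lemma uses the levels built so far to solve a flow problem approximately.

**Lemma 6 (Flow or cut).** *Suppose that the levels below $i$ satisfy (H1). Let $a$ and $b$ be supplies and demands on $U\subseteq V$, and let $F\ge\max(1,a(U),b(U),d_i(U))$. Assume that $F$ and all nonzero entries lie in $[n^{-O(1)},n^{O(1)}]$, and that $\gamma\ge1$ and $1/\varepsilon$ are polylogarithmic. In $\widetilde O(k)$ passes and $\widetilde O(|U|\,n/k^3)$ additional space, we can compute:*

- *a flow $f$ in $G_i$ with congestion $\gamma$ that routes part of $a$ to $b$, visits only $U$ and hubs, and uses $\widetilde O(|U|)$ free arcs;*
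- *a set $S\subseteq U$ with no free arc from $S$ to $U\setminus S$, such that*
$$a(U\setminus S)+b(S)+\gamma\,c(S,U\setminus S)\le\operatorname{val}(f)+\varepsilon F.$$

*Proof.* Order $U$ lexicographically by $\mathcal P_{i-1},\dots,\mathcal P_0$, and cut the order into at most $k$ windows of at most $N=\lceil n/k\rceil$ consecutive vertices. A *level-$j$ cell* is a maximal subset of $U$ that none of $\mathcal P_j,\dots,\mathcal P_{i-1}$ separates. Cells are intervals of the order.

Free arcs go forward in the order, by (H1). Consider a stored arc that goes backward, and let $j_0$ be the highest level that separates its endpoints. It belongs to $R_{j_0+1}$, and it stays in the sets $R_j$ until its tail lies in $C_j$. Hence either it belongs to $R_i$, or we can assign it a level $j<i$ such that it belongs to $R_j$, its tail lies in $C_j$, and its endpoints lie in one level-$j$ cell.

*The algorithm.* Start with $G[U]$. For each level $1\le j<i$ and each level-$j$ cell $Q$ that meets several windows, add a private copy of the level-$j$ hub, restricted to $Q$. Each copy forms a window of its own. Multiply the capacities by $\gamma$, and attach two new terminals by arcs of capacities $a$ and $b$.

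Apply Theorem 4 with accuracy $\varepsilon/2$ and $h=Ck(L/\psi+\gamma)/\varepsilon$, for a large constant $C$. Let $f$ be a maximum flow on the stored arcs and $K$. Merging the hub copies turns $f$ into a flow in $G_i$.

Let $\widehat G$ be the network without hubs in which the free arcs are replaced by *all* forward pairs $e$ with $z_e(x)\le\operatorname{len}(e)$. It contains every true free arc inside $U$, and it is determined by the memory. We let $S$ be the source side of a minimum cut of $\widehat G$. It remains to show that a maximum flow $\widehat f$ of $\widehat G$ has value at most $\operatorname{val}(f)+\varepsilon F$.

*Shortening the paths.* Decompose $\widehat f$ into simple paths. On each path, independently mark each backward crossing arc that has a level, with probability $\psi$. Now follow the path. On reaching the tail of a marked arc of level $j$ in cell $Q$, jump through the hub of $(j,Q)$ to the tail of the last such marked arc on the path, and traverse that arc. A hub arc at $v$ is used only if the path arc leaving $v$ is a marked arc of that level. So the expected flow respects the hub capacities $\gamma\psi d_j(v)$.

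Fix $(j,Q)$ and condition on the marks of all other cells. In expectation, the new path traverses at most $1/\psi$ backward crossing arcs of $(j,Q)$ before its jump, and at most $1/\psi$ afterwards. If $Q$ meets $k_Q$ windows, each of these arcs, and the jump, moves back by at most $k_Q-1$ windows. On each level, $\sum_Q(k_Q-1)\le k$. An arc of $R_i$ moves back by at most $k$ windows, and the total forward movement exceeds the total backward movement by at most $k$.

The arcs of $R_i$ carry total flow at most $\gamma d_i(U)\le\gamma F$. Therefore the expected flow on all crossing arcs, including hub arcs, is $O(kF(L/\psi+\gamma))$. Each new path has $O(n)$ arcs. Thus the last sum in (1) is at most $\varepsilon F/2$ for the shortened flow, and Item 2 of Theorem 4 gives the claim. ∎

### 4.2 Building one level

**Lemma 7.** *Given the levels below $i$, we can build level $i$ with properties (H1)–(H3) in $\widetilde O(k)$ passes and $\widetilde O(n^2/k^3)$ space.*

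*Proof.* Write $d=d_i$. Let $\varepsilon=1/(C\log n)$ and $\gamma=C'\log^2n$, for large constants $C$ and $C'\gg C$. We start with the single part $V$ and play the following game on each part $U$ with $F=d(U)>0$. Call $A\subseteq U$ *balanced* if $F/8\le d(A)\le7F/8$.

*The game.* We maintain a weighted directed graph $Y$ on $U$, initially empty. In each round, find a balanced set $A$ with $d(A)\le F/2$ such that the arcs of $Y$ between $A$ and $U\setminus A$ weigh at most $F/100$ in total. If there is none, the game ends. Let $a$ be the restriction of $d$ to $A$. Let $b$ be the restriction of $d$ to $U\setminus A$, scaled down to total $d(A)$. Apply Lemma 6 to $(a,b)$ and to $(b,a)$, and keep the free arcs of both flows.

Suppose that one flow has value less than $d(A)-2\varepsilon F$. Then its set $S$ satisfies
$$d(S)\ge\varepsilon F,\qquad d(U\setminus S)\ge\varepsilon F,\qquad c(S,U\setminus S)\le F/\gamma.$$
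We replace $U$ by the two parts $U\setminus S$ and $S$, in this order, and start new games on them.

Otherwise, decompose both flows into paths and add one *real* arc to $Y$ for each path. Add *fake* arcs of total weight at most $4\varepsilon F$ to complete both transports. This keeps $Y$ Eulerian.

*Number of rounds.* We use the entropy argument of [KKOV07]. View the completed transport from $a$ to $b$ in round $j$ as a symmetric weight function $Y_j$. Its row sums are at most $d$. Draw $X_0\in U$ with probability proportional to $d$. In round $j$, move from $u$ to $v$ with probability $Y_j(u,v)/(2d(u))$, and otherwise stay.

Fix round $j$ with its set $A$, and let $p_u=\Pr[X_0\in A\mid X_{j-1}=u]$. By the choice of $A$, the mean of $|p_{X_{j-1}}-1_A(X_{j-1})|$ is at most $1/100$. The law of $X_0$ given $X_j=u$ is a mixture of its laws given $X_{j-1}=v$. The term $v=u$ has weight at least $1/2$, and each other term has weight $Y_j(u,v)/(2d(u))$. Pinsker's inequality gives
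$$H(X_0\mid X_j)-H(X_0\mid X_{j-1})\ge\sum_{u,v}\frac{Y_j(u,v)}{2F}(p_u-p_v)^2\ge\frac{d(A)}F-\frac2{100}\ge\frac1{10}.$$
So a game has $O(\log n)$ rounds.

*Pruning.* Suppose that the game ends without a split. Since $Y$ is Eulerian, every balanced set has outgoing weight at least $F/200$. For large $C$, at least $F/400$ of this weight is real.

Start with $U'=U$. While some $S\subset U'$ with $0<d(S)\le d(U')/2$ has real weight less than $d(S)/400$ to $U'\setminus S$, or from $U'\setminus S$, remove $S$ from $U'$. We claim that $d(U')\ge3F/4$ throughout.

If not, stop when the removed weight first exceeds $F/4$. It is then at most $5F/8$. List the sets removed for small incoming weight in order of removal, then $U'$, and then the other removed sets in reverse order. The real arcs that go backward in this list weigh less than $F/400$. One of the two kinds of removed sets has a balanced union, which is a prefix or a suffix of the list. This is a contradiction.

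We add the final $U'$ to $C_i$. By max-flow min-cut, every zero-sum demand on $U'$ that is bounded by $d$ can be routed on the real arcs with congestion $400$. It can therefore be routed in $G_i$ with congestion $O(\gamma\log n)$. Flows of different parts use different arcs. This proves (H3), for a suitable $1/\psi=O(L\gamma\log n)$.

*Remaining properties.* Property (H1) holds by Lemma 6. The splits have depth $O(\log n/\varepsilon)$, so the backward arcs have capacity at most $c(R_i)/4$ when $C'$ is large. Also $d(V\setminus C_i)\le c(R_i)/4$. This proves (H2). Games at the same depth involve disjoint sets and share passes, which gives the resource bounds. ∎

### 4.3 Proof of Theorem 1

Convert the input into a split network $G$ with maximum flow value $\mathrm{OPT}$, and build the $L$ levels. By (H2), $R_{L+1}$ is empty. Apply Lemma 6 with $i=L+1$, $U=V$, $\gamma=1$, $\varepsilon=1/10$, supply $F$ at $s$, and demand $F$ at $t$, for every power of two $F\le c(R_1)$. Keep the free arcs of these flows. If $F\le\mathrm{OPT}<2F$, the flow has value at least $\mathrm{OPT}/3$ in $G_{L+1}$.

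By (H3), removing the level-$j$ hubs and rerouting their flow multiplies the congestion by at most $1+1/L$. Removing all hubs leaves congestion less than $3$. Thus the stored and kept arcs of $G$ support a flow of value at least $\mathrm{OPT}/9$.

Compute an integral maximum flow on these arcs in memory, and pass to the residual network. This is again a split network, with $\widetilde O(n)$ additional stored arcs. After $O(\log n)$ repetitions the flow is maximum. In the final residual network, the call with $F=1$ finds a flow of value zero. The left side of the inequality in Lemma 6 is then an integer less than $1$, so $S$ is a minimum cut. ∎

## 5 Computing Windowed Flows

This section proves Theorem 4. Potentials are vectors on the nonterminal vertices, extended by $x_s=1$ and $x_t=0$. We describe the algorithm with exact minimizers and justify this in Appendix A.

### 5.1 The objective

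Let $\sigma_0=\Theta(n^{-3})$ be a power of two, and let $\Sigma$ be the set of powers of two in $[\sigma_0,4]$. The *barrier* of a window is
$$B(x)=\sum_{\sigma\in\Sigma}\sum_v Z_{v,\sigma}^{1/p},\qquad Z_{v,\sigma}=\sum_{e\ni v}\exp\bigl(z_e(x)/\sigma\bigr),$$
where $v$ and $e$ range over the vertices and free arcs of the window. Each term is a $p$-norm of positive convex functions, so $B$ is convex. At a constant potential, each term is at most $2$.

For large constants $C_1,C_2,C_3$, let
$$\mu=\frac{\varepsilon F}{2\nu|\Sigma|},\qquad \kappa=\frac1{C_1h\log n},\qquad \tau=\frac{\varepsilon\kappa}{C_2\log n},\qquad T=\Bigl\lceil\frac{C_3\log n}{\varepsilon\tau}\Bigr\rceil.$$

Add stored *guard arcs* $(v,s)$ and $(t,v)$ for every nonterminal $v$. They have a large polynomial capacity $\Gamma$, fixed in Lemma 9, and they never leave the source side of an $s$–$t$ cut. Let $\chi(z)=\int_0^{z_+}\min(u/\sigma_0,1)\,du$, so that $(z-\sigma_0)_+\le\chi(z)\le z\chi'(z)$. With $B_i$ the barrier of window $i$, define
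$$\Phi(x)=\mu\sum_iB_i(x)+\sum_{\substack{e\text{ stored}\\\text{noncrossing}}}c_e\chi(z_e(x)),$$
$$\Psi(y)=\sum_{\substack{e\text{ stored}\\\text{crossing}}}c_e\chi(z_e(y)-\kappa)+\frac{\varepsilon F}{\nu^2}\sum_{\substack{e\text{ free}\\\text{crossing}}}\exp(z_e(y)/\kappa).$$
The function $\Phi$ is a sum of separate functions for the windows.

Let $f_e$ be the derivative of $\Phi(x)$ or $\Psi(y)$ with respect to $z_e$. Then $f$ is nonnegative and respects the capacities. Its net outflow at the nonterminal vertices is $\nabla\Phi(x)+\nabla\Psi(y)$.

If $\|x-y\|_\infty\le\kappa/2$, then $|z_e(x)-z_e(y)|\le\kappa$. The bounds on $\chi$ and the inequality $e^u(u-1)\ge-1$ then give
$$f_ez_e(x)\ge c_e\bigl(z_e(x)-\operatorname{len}(e)\bigr)_+\ \text{ for stored }e,\qquad \sum_{e\text{ free, crossing}}f_ez_e(x)\ge-\varepsilon F.\tag{2}$$

### 5.2 The iteration

Start with $x=y=x^0$, where $x^0$ is the constant vector $1/2$. Note that $\Phi(x^0)\le F+\varepsilon F$. Let $g=\nabla\Phi(x^0)+\nabla\Psi(x^0)$. We maintain a *load factor* $\omega$, initially $1$, and *masses* $M_v$, initially $F/\nu$. The *imbalance* is
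$$r=\omega g-\nabla\Phi(x)-\nabla\Psi(y),$$
which is initially zero.

A round has two *half-steps*. The first has $(\Theta,w)=(\Phi,x)$ and $\ell=-\omega g/T$, and it multiplies $\omega$ by $1-1/T$. The second has $(\Theta,w)=(\Psi,y)$ and $\ell=0$. Each half-step does the following.

1. Using the imbalance $r$ from before the half-step, add to $w$ the vector
$$\Delta=\operatorname*{argmin}_{\|\Delta\|_\infty\le\tau}\ \Theta(w+\Delta)-\langle\nabla\Theta(w)+2r+\ell,\Delta\rangle+\tfrac12\sum_vM_v\Delta_v^2.\tag{3}$$
2. Compute the new imbalance $r^+$. For each $v$ with $|r_v^+|>\tau M_v/4$, *raise* the mass to $M_v^+=8|r_v^+|/\tau$.

A raise at least doubles the mass, and $|r_v|\le\tau M_v/4$ holds after every half-step. We stop after $T'=O(T\log n)=\widetilde O(h)$ rounds, when $\omega\|g\|_1\le\varepsilon F$.

### 5.3 The energy argument

Let $M$ be the diagonal matrix of masses, and let $\Delta'=\nabla\Theta(w+\Delta)-\nabla\Theta(w)$. Optimality in (3) means that
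$$\Delta'+M\Delta+\lambda=2r+\ell,$$
where $\lambda_v$ vanishes unless $|\Delta_v|=\tau$ and has the sign of $\Delta_v$. Consequently,
$$r^+=r+\ell-\Delta'=M\Delta+\lambda-r.\tag{4}$$
The *work* of the half-step is $W=\langle\Delta,\Delta'+\lambda\rangle$. Let $I$ be the sum of $\langle\Delta,\ell\rangle$ over all half-steps so far.

**Lemma 8.** *At all times, $\sum_vM_v\le F+64I/\tau^2$, and the total work is at most $9I$.*

*Proof.* Let $\widehat r=r^+-\lambda$. By (4), we have $r+\widehat r=M\Delta$ and $r-\widehat r=\Delta'+\lambda-\ell$. Hence
$$\sum_v\Bigl(\frac{\widehat r_v^2}{M_v}+\tau|\lambda_v|\Bigr)+\langle\Delta,\Delta'\rangle=\sum_v\frac{r_v^2}{M_v}+\langle\Delta,\ell\rangle.$$

If $\lambda_v\ne0$, then $\widehat r_v=M_v\Delta_v-r_v$ has the sign of $\lambda_v$ and absolute value at least $3\tau M_v/4$, so $v$ is raised. Thus a vertex that is not raised contributes exactly $(r_v^+)^2/M_v$ to the left side.

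A raised vertex has $|\widehat r_v|>\tau M_v/4$ and $|r_v^+|=|\widehat r_v|+|\lambda_v|$. It contributes at least
$$\frac{\tau|r_v^+|}4=\frac{(r_v^+)^2}{M_v^+}+\frac{\tau^2M_v^+}{64}.$$

Summing over the half-steps, we obtain
$$\sum\langle\Delta,\Delta'\rangle+\frac{\tau^2}{64}\sum_{\text{raises}}M_v^+\le I.$$
All terms are nonnegative by convexity. This bounds the masses. It also bounds the work, because $\tau|\lambda_v|\le\tau|r_v^+|=\tau^2M_v^+/8$ at each raise. ∎

**Lemma 9.** *After every half-step:*

1. *$\|x-y\|_\infty\le\kappa/2$.*
2. *$I\le\varepsilon\tau F/32$ and $\|r\|_1\le\varepsilon F$.*
3. *$x\in[-1/2,3/2]^\nu$, and $\Phi(x)$, $\Psi(y)$ and their gradients are polynomially bounded.*

*Proof.* We use induction on the half-steps.

*Item 1.* By Lemma 8 and the induction hypothesis, each vertex has been raised $O(\log n)$ times. In a half-step that does not raise $v$, equation (4) gives $\Delta_v=(r_v+r_v^+)/M_v$. These terms enter $x_v-y_v$ with alternating signs. Over a run of such half-steps, they telescope to at most $\tau/2$. Each other half-step contributes at most $\tau$. So $|x_v-y_v|=O(\tau\log n)\le\kappa/2$.

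*Item 2.* Let $\omega_j$ and $x^j$ be the values after the first half-step of round $j$, and let $\xi_j=\langle g,x^0-x^j\rangle$. Summation by parts gives, after that half-step,
$$I=\sum_{i\le j}\frac{\omega_{i-1}}T(\xi_i-\xi_{i-1})=\frac{\omega_{j-1}\xi_j}T+\frac1{T^2}\sum_{i<j}\omega_{i-1}\xi_i\le\frac{O(\log n)}T\max_{i\le j}(\omega_i\xi_i)_+.$$
By the definition of $r$, at the corresponding time we have
$$\omega_i\xi_i=\langle\nabla\Phi(x)+\nabla\Psi(y)+r,\;x^0-x\rangle\le\Phi(x^0)+\varepsilon F+2\|r\|_1.$$
Here the first term is bounded by convexity and the second by (2). The third uses $x\in[-1,2]^\nu$, which follows from the induction hypothesis.

Lemma 8 gives $\|r\|_1\le\frac\tau4\sum_vM_v\le\tau F/4+16I/\tau$. Therefore
$$I\le\frac{O(\log n)}T\Bigl(F+\frac I\tau\Bigr).$$
For large $C_3$, this implies both bounds. The second half-step leaves $I$ unchanged.

*Item 3.* By (4), $\nabla\Psi(y)$ changes by $r-r^+$ in each second half-step. Together with Item 2 and the definition of $r$, this bounds the $\ell_1$ norms of both gradients by a polynomial $\Gamma_0\ge F$ that does not depend on $\Gamma$. Convexity gives $\Phi(x)\le\Phi(x^0)+2\Gamma_0\le4\Gamma_0$, and it bounds $\Psi(y)$ similarly. With $\Gamma=20\Gamma_0$, the guard arcs force $x\in[-1/2,3/2]^\nu$. ∎

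### 5.4 Correctness

Consider the final $x$, $y$, and $f$. Since $\Phi(x)$ and $\Psi(y)$ are polynomially bounded, noncrossing free arcs have $z_e(x)=O(\sigma_0\log^2n)\le n^{-2}$. Crossing free arcs have $z_e(x)=O(\kappa\log n)\le1/h$. This proves Item 1 of Theorem 4.

The flow $f$ violates conservation by at most $2\varepsilon F$ in total. If $\operatorname{val}(f)$ denotes its net outflow at $s$, then
$$\operatorname{val}(f)\ge\sum_ef_ez_e(x)-4\varepsilon F.$$
The noncrossing free arcs contribute $\mu\sum_i\langle\nabla B_i(x),x-x^0\rangle\ge-\mu\sum_iB_i(x^0)\ge-\varepsilon F$ to this sum. With (2), we get
$$\operatorname{val}(f)\ge\sum_{e\text{ stored}}c_e\bigl(z_e(x)-\operatorname{len}(e)\bigr)_+-6\varepsilon F.$$

Now read the free arcs with their values $f_e$, and maintain a forest $K$ as in [AJJST22]. Whenever an undirected cycle appears, push flow around it until one of its arcs becomes empty. This preserves all net outflows. Every cut of the network formed by $K$ and the stored arcs therefore has capacity at least $\operatorname{val}(f)-2\varepsilon F$. Rescaling $\varepsilon$ proves Item 2.

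### 5.5 Space and passes

**The crossing arcs.** In the box of (3), each $z_e$ changes by at most $\kappa$. Fact 5 therefore gives a Laplacian $\widetilde{\mathbf L}$ such that the Hessian of the streamed part of $\Psi$ lies between $\widetilde{\mathbf L}/6$ and $3\widetilde{\mathbf L}$ throughout the box.

At each iterate, we replace this part by its linearization plus $\frac32\|\cdot\|_{\widetilde{\mathbf L}}^2$, keep all other terms, and minimize in memory. Comparing with a step $1/18$ of the way to the optimum shows that the error shrinks by a factor $17/18$. So this half-step takes $\widetilde O(1)$ passes and $\widetilde O(\nu)$ space.

**A single window.** Call a potential on a window *tame* if its entries lie in $[-1,2]$ and $B(x)\le n^{c_0}$, for a large constant $c_0$. We prove the following lemma in Section 6.

**Lemma 10 (Barrier sketch).** *For every constant $c$, there is $\vartheta=1/\operatorname{polylog}n$ with the following property. Given a window with $N$ vertices, a tame $x$, and $d\ge1$, we can use $O(1)$ passes and $\widetilde O(Nd)$ space to store a function $U\ge B$, which may take the value $\infty$. For every tame $x^*$, with $\bar x=(1-\vartheta)x+\vartheta x^*$ and $\bar B=(1-\vartheta)B(x)+\vartheta B(x^*)$,*
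$$\bar B-B(\bar x)\le d\quad\Longrightarrow\quad U(\bar x)\le\bar B+n^{-c}.$$

Suppose that we want to minimize $B+q$ over a box, where $q$ is a convex function held in memory. Let $x^\circ$ be a starting point in the box, and let $\Lambda^\circ$ be the tangent of $B$ at $x^\circ$. In iteration $j$, apply Lemma 10 at the current point with parameter $2d$. Then minimize $U+q$ over the box, subject to
$$U\le\Lambda^\circ+d+jn^{-c}.$$
The current point is always feasible. All iterates satisfy $D_B(\cdot,x^\circ)\le2d$.

Suppose that the true minimizer $x^*$ has $D_B(x^*,x^\circ)\le d$. Since $B\ge\Lambda^\circ$, the hypothesis of Lemma 10 holds in every iteration, and $\bar x$ is feasible. So each iteration multiplies the error by at most $1-\vartheta$, up to an additive $n^{-c}$. After $\widetilde O(1)$ iterations we have found $x^*$ to any inverse-polynomial accuracy.

We test the result by computing the gradient, and we double $d$ after a failure, starting from $d=1$. Thus we find $x^*$ in $\widetilde O(1)$ passes and $\widetilde O\bigl(N(1+D_B(x^*,x^\circ))\bigr)$ space.

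**All windows together.** Consider a first half-step with work $W$. Let $u=2r+\ell$, and let $\Delta(\beta)$ be the minimizer in (3) with $\beta u$ in place of $u$. Then $\Delta(0)=0$. We compute $\Delta(1/m),\Delta(2/m),\dots,\Delta(1)$ in $m$ *substeps*, each starting from the previous solution.

Comparison with $\Delta=0$ and Lemma 9 show that $\Phi$ is polynomially bounded at these solutions. Also $\|\nabla B\|_1\le2B/\sigma_0$. Hence all points used by the window solver are tame when $c_0$ is large.

Let $\Delta_j$ be the increment in substep $j$, let $v_j=u/m-M\Delta_j$, and let $W_j=\langle\Delta_j,v_j\rangle$. The vector $v_j$ is the change in $\nabla\Phi+\lambda$. By convexity, $W_j$ is at least $\mu$ times the sum of the divergences $D_{B_i}$ of the substep. So all windows can perform the substep together in $\widetilde O(1)$ passes and $\widetilde O(\nu+NW_j/\mu)$ space.

In the norm defined by $M^{-1}$, we have $\|M\Delta_j-v_j\|^2=\|u\|^2/m^2-4W_j$. Consequently,
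$$\|u\|^2-4W=\Bigl\|\sum_j(M\Delta_j-v_j)\Bigr\|^2\le m\sum_j\|M\Delta_j-v_j\|^2=\|u\|^2-4m\sum_jW_j.$$
Thus $W_j\le W/m$. If $m\ge Wh^2/(\mu\nu)$, every substep fits in $\widetilde O(\nu+\nu N/h^2)$ space.

We try $m=1,2,4,\dots$, abandoning an attempt before it exceeds this space. The half-step then takes $\widetilde O(1+Wh^2/(\mu\nu))$ passes. By Lemmas 8 and 9, the total work is at most $\tau F$. The total number of passes is therefore
$$\widetilde O\Bigl(T'+\frac{\tau Fh^2}{\mu\nu}\Bigr)=\widetilde O(h).$$
This completes the proof of Theorem 4. ∎

## 6 Sketching the Barrier

This section proves Lemma 10. All arcs are free arcs of one window. The quantities $z_e$ and $Z_{v,\sigma}$ are evaluated at the given point $x$. For a displacement $\Delta$, write $\delta_e=z_e(\Delta)$.

At every tame point, all arcs satisfy $z_e\le\zeta:=c_0p\sigma_0\ln n$. For a large constant $C$, set
$$\eta=10^{-9},\qquad\Lambda=C\log^2n,\qquad\rho=\frac{\eta}{20p\Lambda},\qquad\vartheta=\frac\rho p.$$

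### 6.1 Reduction to a sum of exponentials

Define
$$\pi_{v,\sigma}(e)=\frac{\exp(z_e/\sigma)}{Z_{v,\sigma}},\qquad w_{e,\sigma}=\frac1p\sum_{v\in e}Z_{v,\sigma}^{1/p}\pi_{v,\sigma}(e),$$
$$\widehat B(\Delta)=B(x)+\sum_{e,\sigma}w_{e,\sigma}\bigl(\exp(\delta_e/\sigma)-1\bigr).$$
Concavity of the $p$-th root and Jensen's inequality give, respectively,
$$B(x+\Delta)\le\widehat B(\Delta),\qquad\widehat B(\Delta/p)\le\Bigl(1-\frac1p\Bigr)B(x)+\frac1pB(x+\Delta).\tag{5}$$

Let $x^*$ satisfy the hypothesis of Lemma 10. We call $\Delta=\bar x-x$ the *target displacement*. For this displacement, put
$$J=(1-\rho)\widehat B(0)+\rho\widehat B(\Delta/\rho)-\widehat B(\Delta).$$
By (5), we have $\widehat B(\Delta)+J\le\bar B$ and $J\le d$. It therefore suffices to construct $U$ with $U(x+\cdot)\ge\widehat B$ and $U(\bar x)\le\widehat B(\Delta)+J+n^{-c}$.

Let $\varphi(t)=\min(t^2/\rho,|t|,1)$. The function $\rho(e^{t/\rho}-1)-(e^t-1)$ is at least $\varphi(t)/50$. Indeed, it vanishes at zero, its derivative is at least $t/(2\rho)$ for $t\ge0$, and its derivative is at most $-\min(|t|/\rho,1)/11$ for $-1\le t\le0$ and negative beyond. So the target displacement satisfies
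$$\sum_{e,\sigma}w_{e,\sigma}\,\varphi(\delta_e/\sigma)\le50J\le50d.\tag{6}$$

### 6.2 Safe arcs

The *home scale* of an arc $e$ is the least $\bar\sigma\in\Sigma$ with $\bar\sigma\ge2\zeta-z_e$. Then $|z_e|\le\bar\sigma$ and $\zeta\le\bar\sigma$. Since $x^*$ is tame, the target displacement has
$$\delta_e\le\vartheta(\zeta-z_e)\le\rho\bar\sigma.\tag{7}$$

The *class* of $e=(u,v)$ is the pair $(\bar\sigma,Z)$, where $Z\ge1/4$ is the power of two with $Z\le\min(Z_{u,\bar\sigma},Z_{v,\bar\sigma})<2Z$. There are $O(\log^2n)$ classes.

**Lemma 11.** *For each class, one pass and $\widetilde O(N)$ space give a test that declares all but $\widetilde O(Nd)$ of its arcs* safe*, with the following guarantee for some $D=\widetilde O(d)$. For every $\Delta$ satisfying (6), there are a set $X_0$ of at most $D$ vertices and a vector $\beta$ that agrees with $\Delta$ outside $X_0$. They satisfy $|z_e(\beta)|\le\rho\bar\sigma$ on each safe arc $e$ whose endpoints each lie outside $X_0$ or meet more than $D$ safe arcs of the class.*

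*Proof.* Let $V_Z=\{v:Z_{v,\bar\sigma}\ge Z\}$. Give every arc of the window the weight
$$q_e=\sum_{v\in e\cap V_Z}\pi_{v,\bar\sigma}(e).$$
Let $\mathbf L$ be the resulting Laplacian and $\mathbf Q$ the diagonal matrix of weighted degrees $Q_v$, omitting isolated vertices. The definitions give four facts:

- $q_e\le6/Z$ for all arcs;
- $q_e\le4p\,w_{e,\bar\sigma}$ for all arcs;
- $q_e\ge1/(6Z)$ for the arcs of the class;
- $Q_v\ge1$ for $v\in V_Z$.

*There are few small eigenvalues.* Each arc of positive weight has an endpoint in $V_Z$, and there are no parallel arcs. So the square of the normalized adjacency matrix has trace
$$2\sum_{e=(u,v)}\frac{q_e^2}{Q_uQ_v}\le\frac{12}Z\sum_{e=(u,v)}\Bigl(\frac{q_e}{Q_u}+\frac{q_e}{Q_v}\Bigr)\le\frac{12N}Z.$$
Hence $\mathbf Q^{-1}\mathbf L$ has at most $48N/Z$ eigenvalues that are at most $1/2$. The same holds for $\mathbf Q^{-1}\widetilde{\mathbf L}$, where $\widetilde{\mathbf L}$ comes from Fact 5.

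Let $\lambda_i\in[0,4]$ be the eigenvalues of $\mathbf Q^{-1}\widetilde{\mathbf L}$, with $\mathbf Q$-orthonormal eigenvectors $\mathbf f_i$. Let $\mathbf S=(\mathbf I-\mathbf Q^{-1}\widetilde{\mathbf L}/4)^m$. A nonempty class has $Z\le3N$, so a suitable $m=O(\log n)$ gives $\sum_i(1-\lambda_i/4)^{2m}\le49N/Z$.

*The test.* Define
$$\varrho_e=\sum_{\lambda_i>0}(1-\lambda_i/4)^{2m}\,\frac{z_e(\mathbf f_i)^2}{\lambda_i}.$$
Since $\mathbf L\preceq\widetilde{\mathbf L}$, we have $\sum_eq_e\varrho_e\le49N/Z$. Thus the values $\varrho_e$ of the class sum to at most $300N$. Let $E=800pd$, and declare an arc of the class safe if $\varrho_e\le\rho^2/(64E)$. Only $\widetilde O(Nd)$ arcs fail this test.

*The guarantee.* The Gaussian kernel gives a map $\phi$ from $\mathbb R$ to a Hilbert space with $\langle\phi(a),\phi(b)\rangle=e^{-(a-b)^2}$. It satisfies
$$\min((a-b)^2,1)\le\|\phi(a)-\phi(b)\|^2\le2\min((a-b)^2,1).$$
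Put $\mathbf y_v=\phi(\Delta_v/\bar\sigma)$ and $\bar{\mathbf y}=\mathbf S\mathbf y$. By (6), the quadratic form of $\widetilde{\mathbf L}$ on $\mathbf y$, summed over coordinates, is at most $E$. Expanding in the eigenvectors and applying Cauchy–Schwarz gives
$$\|\bar{\mathbf y}_u-\bar{\mathbf y}_v\|\le\sqrt{\varrho_eE}\le\rho/8\quad\text{for safe }e=(u,v).$$
The same expansion gives $\sum_vQ_v\|\mathbf y_v-\bar{\mathbf y}_v\|^2\le mE$. Therefore the set
$$X_0=\{v\in V_Z:\|\mathbf y_v-\bar{\mathbf y}_v\|>\rho/8\}$$
has size at most $D=\lceil64mE/\rho^2\rceil$.

If $v\in X_0$ meets more than $D$ safe arcs, one of them joins it to a vertex $v'\notin X_0$. Set $\beta_v=\Delta_{v'}$ in this case, and $\beta_v=\Delta_v$ otherwise. Each endpoint $v$ covered by the lemma has $\|\phi(\beta_v/\bar\sigma)-\bar{\mathbf y}_v\|\le\rho/4$. The triangle inequality finishes the proof. ∎

### 6.3 The sketch

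Let $D'=\lceil D/\sqrt\eta\rceil$. We store all unsafe arcs. For each class, vertex $v$, and scale $\sigma$, we also store the $D'$ safe arcs of the class at $v$ with the largest weights $w_{e,\sigma}$, or all of them if there are fewer. The remaining arcs are *light*.

For each class, we store a spanner of its light arcs from Fact 5. Call a scale $\sigma$ *active* for the class if $\sigma\ge\bar\sigma/\Lambda$. For each class and active scale, we store:

- a sparsifier $\widetilde{\mathbf L}$ of the light arcs with weights $w_e=w_{e,\sigma}$;
- the total weight $w^\circ(v)$ and the largest weight $w^*(v)$ of the light arcs at each vertex $v$.

Write $\bar w(v)=w^\circ(v)+D'w^*(v)$. All of this takes $O(1)$ passes and $\widetilde O(Nd)$ space.

**Witnesses.** Fix a class. For a displacement $\Delta$ and a vector $\Delta'$, let $\alpha_v=\Delta_v-\Delta'_v$ on $V^+$ and $\alpha_v=\Delta'_v-\Delta_v$ on $V^-$. Then
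$$\delta_e=z_e(\Delta')+\alpha_u+\alpha_v\qquad\text{for }e=(u,v).$$
We call $\Delta'$ a *witness* for $\Delta$ if $\alpha\le0$, at most $D$ entries of $\alpha$ are nonzero, and $|z_e(\Delta')|\le10\rho\bar\sigma$ on the spanner. A witness has $|z_e(\Delta')|\le\eta\bar\sigma/\Lambda$ on all light arcs of the class.

**Inactive scales.** If $\sigma$ is inactive, then $\bar\sigma>\Lambda\sigma_0\ge8\zeta$, so the arcs of the class have $z_e\le-\bar\sigma/4$. Hence $w_{e,\sigma}\le\exp(-\bar\sigma/(4p\sigma))$. When a witness exists, each light arc has $\delta_e\le\bar\sigma/\Lambda$. Its term in $\widehat B$ then has absolute value at most $\exp(-\Lambda/(8p))$. For large $C$, all these terms total at most $n^{-c}/2$ in absolute value.

**Active scales.** Let $t_e=z_e(\Delta')/\sigma$ and $A_v=1-\exp(\alpha_v/\sigma)$. On light arcs we have $|t_e|\le\eta$ and $\exp(\delta_e/\sigma)=e^{t_e}(1-A_u)(1-A_v)$. Consequently,
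$$\bigl|\exp(\delta_e/\sigma)-1-t_e+A_u+A_v\bigr|\le\frac{3t_e^2}{\sqrt\eta}+\sqrt\eta\,(A_u^2+A_v^2)+2A_uA_v.$$
At most $D$ of the numbers $A_v$ are nonzero. So the weighted sum of the last terms is at most $\sum_vDw^*(v)A_v^2$. The light terms of this class and scale therefore sum to $\mathrm{Est}\pm\mathrm{Err}$, where
$$\mathrm{Est}=\sum_{e\text{ light}}w_et_e-\sum_vw^\circ(v)A_v,\qquad\mathrm{Err}=\frac{3\,\Delta'^{\top}\widetilde{\mathbf L}\Delta'}{\sqrt\eta\,\sigma^2}+\sqrt\eta\sum_v\bar w(v)A_v^2.$$
Both can be computed from the sketch, since $\sum_ew_et_e$ depends only on $\Delta'$ and the degrees $w^\circ$.

**The function $U$.** Define $U(x+\Delta)$ as the sum of:

- $B(x)+n^{-c}/2$;
- the exact terms of $\widehat B(\Delta)$ for the arcs that we stored;
- for each class, the minimum over witnesses of $\mathrm{Est}+\mathrm{Err}$, summed over the active scales.

If some class has no witness, the value is $\infty$. The preceding bounds show that $U(x+\Delta)\ge\widehat B(\Delta)\ge B(x+\Delta)$.

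### 6.4 Accuracy at the target

Let $\Delta$ be the target displacement. It remains to find witnesses with $2\sum\mathrm{Err}\le J$.

Fix a class, and take $X_0$ and $\beta$ from Lemma 11. Every endpoint of a light arc meets at least $D'\ge4D$ safe arcs. Let $X\subseteq X_0$ consist of those endpoints $v$ of light arcs with $|\Delta_v-\beta_v|\ge4\rho\bar\sigma$. Let $\Delta'$ equal $\beta$ on $X$ and $\Delta$ elsewhere. Then $|z_e(\Delta')|\le9\rho\bar\sigma$ on all light arcs.

Let $v\in X$, and let $e$ be a safe arc that joins $v$ to a vertex outside $X_0$. Such an arc exists, and it satisfies $|\delta_e-\alpha_v|\le\rho\bar\sigma$. By (7), $\alpha_v\le2\rho\bar\sigma$. Since $|\alpha_v|\ge4\rho\bar\sigma$, we conclude that $\alpha_v<0$. Thus $\Delta'$ is a witness. Moreover, every such arc has $|\delta_e|\ge\frac34|\alpha_v|$.

Fix an active scale $\sigma$, and let $S=\sum_ew_e\varphi(\delta_e/\sigma)$, summed over the class. The safe arcs that join $v\in X$ to vertices outside $X_0$ weigh at least
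$$w^\circ(v)+(D'-2D)w^*(v)\ge\bar w(v)/2.$$
Each of them has $\varphi(\delta_e/\sigma)\ge\varphi(\alpha_v/\sigma)/2$, and no arc is counted for two vertices of $X$. Hence
$$\sum_{v\in X}\bar w(v)\,\varphi(\alpha_v/\sigma)\le4S.$$
As $A_v^2\le\varphi(\alpha_v/\sigma)$, the second term of $\mathrm{Err}$ is at most $4\sqrt\eta\,S$.

For the first term, consider a light arc $e$, and recall that $\rho\le\eta$.

- If $e$ avoids $X$, then $t_e=\delta_e/\sigma$ and $|t_e|\le\eta$. So $t_e^2\le\eta\,\varphi(\delta_e/\sigma)$.
- If $e$ meets $v\in X$, then $|t_e|\le\min(\eta,\frac94|\alpha_v|/\sigma)$. So $t_e^2\le6\eta\,\varphi(\alpha_v/\sigma)$.

It follows that $\sum_ew_et_e^2\le25\eta S$, and hence $\mathrm{Err}\le154\sqrt\eta\,S$. Summing over classes and scales with (6), we get
$$2\sum\mathrm{Err}\le15400\sqrt\eta\,J\le J.$$
Therefore $U(\bar x)\le\widehat B(\Delta)+J+n^{-c}\le\bar B+n^{-c}$. This proves Lemma 10. ∎

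## 7 Conclusion and AI Disclosure

Exact bipartite matching and vertex-capacitated maximum flow can be solved deterministically in $\widetilde O(n)$ space and $\widetilde O(n^{1/3})$ passes. Our proof leaves three questions open.

**Problem 12.** Does the same bound hold for minimum-cost flow, or for capacities on the streamed edges?

**Problem 13.** Can one find windows of size $N$ such that flows need only about $\sqrt{n/N}$ crossing arcs per path?

Theorem 4 needs only $N\le h^2$ to run in near-linear space, so such windows would suggest a bound of $n^{1/4}$ passes.

**Problem 14.** Can the algorithm be implemented in polynomial time with the same passes and space?

**AI Disclosure.** This manuscript was written by an AI model. Its proofs have not been refereed or formally verified.

## A Precision and Workspace

**Approximate minimizers.** At all points visited in Section 5, the objectives have polynomially bounded Lipschitz gradients. The masses make (3) strongly convex with an inverse-polynomial modulus. The exponents in these bounds do not depend on the accuracy constant $c$.

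A point with objective error $n^{-c}$ is therefore within $n^{-c/2+O(1)}$ of the minimizer. Move all coordinates that are this close to the boundary of the box onto the boundary. The result satisfies the optimality condition of (3) up to a vector of $\ell_1$ norm $n^{-c/2+O(1)}$. Conversely, this approximate condition implies closeness to the minimizer, and it is the test used in Section 5.5.

The imbalance $r$ is recomputed from its definition after each half-step. So (4) and the estimates derived from it acquire additive errors $n^{-c/2+O(1)}$ per half-step. Their sum is negligible for large $c$.

The minimizations of $U+q$ can be restricted to a sufficiently fine inverse-polynomial grid. The witness in Section 6.4 satisfies its spanner constraints with slack. Its other constraints survive rounding if we round $\Delta$ and $\alpha$ and keep the zeros of $\alpha$. Rounding thus changes the relevant values by an arbitrarily small inverse polynomial.

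**Workspace.** We store numbers in floating point with polylogarithmically many bits. Minimizers, witnesses, sparse subgraphs, flows, and cuts can all be found by enumerating descriptions that fit in the stated space.

Checking a sparsifier is a test of positive semidefiniteness for an explicit rational matrix. So is checking that an arc is safe, because $\varrho_e$ is the least number with $z_e(\mathbf S\mathbf y)^2\le\varrho_e\,\mathbf y^\top\widetilde{\mathbf L}\mathbf y$ for all real vectors $\mathbf y$. Matrix products and characteristic polynomials are computable in uniform NC [Ber84], and hence in polylogarithmic workspace, by recomputing entries when needed. No dense matrix is ever stored.
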